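\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\BR}{\mathbf R}
\newcommand{\BQ}{\mathbf Q}
\newcommand{\BZ}{\mathbf Z}
\newcommand{\hyp}{\mathbf H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\Nov}{\operatorname{Nov}}
\newcommand{\Mod}{\operatorname{Mod}}

\begin{document}

\title{Uniform 1-cochains on Random 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq 4$, we prove that a random closed 3-manifold of Heegaard genus $g$ admits a uniform 1-cochain with probability tending to one. Equivalently, it carries a pseudo-Anosov flow without perfect fits. Thus a typical 3-manifold fibers coarsely, although it is a rational homology sphere.
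\end{abstract}

\maketitle

\section{Introduction}

Calegari [Ca] introduced uniform 1-cochains as a coarse form of fibrations over the circle and of Thurston's slitherings [Th]. Coskunuzer [Co] used a transversely orientable one to produce a pair of genuine laminations and a topological pseudo-Anosov flow. Recently Calegari and Loukidou [CL1, CL2], using work of Kim and of Calegari--Zung, proved that on a closed hyperbolic 3-manifold these coarse structures correspond exactly to pseudo-Anosov flows without perfect fits.

These results leave open the question of existence. As explained in [Co], the hope behind the subject was that uniform 1-cochains are abundant, because quasimorphisms are. The Weeks manifold has none [CD], so the most one can ask is that a typical manifold has one. The usual constructions do not decide this. A random closed 3-manifold has first Betti number zero [DT1], and even a random tunnel number one manifold does not fiber [DT2]. The Gabai--Mosher construction [Mo] gives flows on most Dehn fillings of a fixed cusped manifold, but it does not exclude perfect fits, and it leaves out infinitely many slopes.

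We show that a typical manifold does have a uniform 1-cochain.

\subsection{Definitions:}

\begin{defn}
A function $\phi:\pi\to\BR$ on a finitely generated group is a {\it quasimorphism} if $|\phi(\alpha\beta)-\phi(\alpha)-\phi(\beta)|$ is bounded. It is {\it uniform} if it is unbounded and $\{|\phi|\leq C\}$ is coarsely connected for large $C$. A {\it uniform 1-cochain} is a homogeneous uniform quasimorphism for which this set is also coarsely simply connected.
\end{defn}

For closed hyperbolic 3-manifolds the last condition is automatic: by Heim and Thomas [HT], the set is coarsely equivalent to $\hyp^2$.

\begin{defn}
Let $\Sigma$ be a closed oriented surface of genus $g$, bounding a handlebody $V_0$. Let $\mu$ be a probability measure on $\Mod(\Sigma)$ whose support is finite and generates $\Mod(\Sigma)$ as a semigroup. Let $\omega_N$ be the position of the $\mu$-random walk at time $N$. Following [DT1], a {\it random 3-manifold of genus $g$} is $M_N=V_0\cup_\Sigma\omega_NV_0$.
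\end{defn}

\textbf{Notation:} The {\it Lagrangian} of a handlebody $V$ with boundary $\Sigma$ is the kernel of $H_1(\Sigma;\BR)\to H_1(V;\BR)$. Distances between curves are taken in the curve graph. The Thurston norm is written $x$, and $Z|S$ is the manifold $Z$ cut along the surface $S$.

\subsection{Main Results:}\

\textbf{Theorem A:} {\it Let $g\geq4$. With probability tending to $1$ as $N\to\infty$, the random manifold $M_N$ admits a uniform 1-cochain and a pseudo-Anosov flow without perfect fits.}

\medskip

Consequently $M_N$ has a transverse pair of very full genuine laminations, obtained by splitting the singular leaves of the flow. It also has a quasigeodesic flow, a faithful action of $\pi_1$ on the circle, and an equivariant sphere-filling curve [Fe, CL2].

\medskip

\textbf{Outline of the Proof:} Let $V\cup_\Sigma W$ be a Heegaard splitting. We drill out a multicurve $c$ which cuts $\Sigma$ into two homeomorphic halves.

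\begin{enumerate}
\item We put compatible bi-orders on the free groups $\pi_1V$ and $\pi_1W$. The Fox matrices of the two halves can then be inverted as Malcev--Neumann series.
\item We twist $c$ along auxiliary curves. For all but boundedly many exponents, the words in these series wind only boundedly around $c$. This is the main step.
\item We find a quasimorphism which tends to infinity along the series. It gives a uniform quasimorphism on an orbifold filling along the surface slope of $c$.
\item The cone locus of this orbifold is a union of singular orbits. This forces almost all Dehn twists along $c$ to give manifolds with flows.
\end{enumerate}

The number of exceptions does not depend on $V$ and $W$. This is essential, since a random word of length $N$ contains twists of size only about $\log N$. What the four steps prove is the following.

\medskip

\textbf{Theorem B:} {\it Let $g\geq4$, and let $k=1$ for even $g$ and $k=2$ for odd $g$. There are a curve $\delta_1\subset\Sigma$, a constant $d_0$, nonempty open sets $U_1,U_2$ of Lagrangians, and mapping classes $f_{m,n}$ for $m,n\in\BZ^k$, with the following property. Let $V,W$ be handlebodies with Lagrangians in $U_1,U_2$ respectively, all of whose meridians have distance at least $d_0$ from $\delta_1$. Then for every $K$, the manifold $V\cup_\Sigma f_{m,n}W$ has a pseudo-Anosov flow without perfect fits for all but a fraction at most $14/K$ of the pairs $(m,n)\in\{1,\dots,K\}^{2k}$.}

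\medskip

Passing from a skew field to a Novikov ring is Kielak's strategy for virtual fibering [Ki]. Here a quasimorphism takes the place of his finite cover. Novikov rings of quasimorphisms are due to Heuer and Kielak [HK].

\section{Preliminaries}

\subsection{Series:}
Let $\pi$ be a free group, or a subgroup of the fundamental group of a compact irreducible orientable 3-manifold with nonempty toral boundary. Then $\BQ\pi$ lies in Linnell's skew field $\cD(\pi)$. We have $\cD(H)\subset\cD(\pi)$ for $H\leq\pi$, and a finite free complex is $\ell^2$-acyclic exactly when it is acyclic over $\cD(\pi)$. See [Li, FL].

Let $G$ be free, with a bi-invariant total order. The formal series with well-ordered support form a skew field $\BQ((G))$, and $\cD(G)$ is the skew subfield generated by $\BQ G$ [Le, Li]. So each element of $\cD(G)$ has an {\it ascending} expansion. The reversed order gives it a {\it descending} expansion. Since $\cD(G)$ is the universal field of fractions, a matrix over $\BQ G$ with invertible augmentation is invertible over $\cD(G)$. The order is {\it led by} $u:G\to\BR$ if $u(\gamma)>0$ implies $\gamma>1$.

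The next lemma is a noncommutative version of the closure properties of grid-based series. We write $\cA^*$ for the monoid generated by $\cA$.

\begin{lem}\label{alphabet}
Let $G$ be finitely generated. The ascending expansion of any element of $\cD(G)$ is supported in $\cA^*B$, where $B$ is finite and $\cA$ is a finite set of positive elements. For any such $\cA$, the prefixes of the words in $\cA$ trace uniform quasigeodesics in $G$.
\end{lem}

\begin{proof}
Deleting letters from a word in $\cA$ strictly lowers its value. By Higman's lemma [Hi], every set of words has finitely many minimal members with respect to deletion.

The series with such supports form a ring, since conjugates of positive elements are positive. To see that it is closed under inversion, divide by the first term. It is then enough to invert $1-y$, where $y$ is supported on positive elements of $\cA^*B$. For $\beta\in B$, consider the words $w$ with $w\beta>1$. Each one reduces by deletion to one of finitely many minimal ones $w_0$. Then $w\beta$ is a product of conjugates of letters by prefixes of $w_0$, followed by $w_0\beta$. These conjugates and the elements $w_0\beta$ form a finite positive set $\cA_1$, and $\sum y^i$ is supported in $\cA_1^*$.

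The words with a given value are pairwise incomparable, so there are finitely many of them. Hence a prefix path cannot return to a ball of given radius after more than a bounded time. A path in a tree with bounded steps and this property is a quasigeodesic.
\end{proof}

For a quasimorphism $\phi$ on $\pi$, let $\Nov(\phi)$ be the ring of series over $\BQ$ which have finitely many terms in each set $\{\phi\leq C\}$. We need the following form of Sikorav's theorem; compare [HK, HT].

\begin{lem}\label{sikorav}
Let $\phi$ be an unbounded quasimorphism on a finitely presented group $\pi$. If $H_1(\pi;\Nov(\pm\phi))=0$ for both signs, then $\phi$ is uniform.
\end{lem}

\begin{proof}
We may take $\phi$ homogeneous, with defect $D$. Use a symmetric generating set containing an element $t$ with $\phi(t)>0$. Let $r$ be the ray $1,t,t^2,\dots$ in the Cayley complex. For a generator $s$ with edge $e_s$, the Novikov cycle $e_s+sr-r$ bounds a Novikov 2-chain. Truncate this chain at a high level. For large $n$ we obtain a finite 1-chain, and so an edge path, from $t^n$ to $st^n$ in $\{\phi\geq D+1\}$.

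Translates of these paths turn a path from $\alpha$ to $\beta$ into a path from $\alpha t^n$ to $\beta t^n$ on which the minimum of $\phi$ is larger by at least $1$. By iteration, any two points of $\{|\phi|\leq C\}$ are joined in $\{\phi\geq-C-D\}$. Likewise they are joined in $\{\phi\leq C+D\}$. The Cayley complex is simply connected, so by Mayer--Vietoris they are joined in a bounded neighborhood of the intersection of these two sets.
\end{proof}

\subsection{Cutting along surfaces:}\label{cutting}
Let some co-oriented surfaces in general position cut a compact 3-manifold $Z$ into {\it regions} $X_\alpha$. Let $\partial_+X_\alpha$ be the union of the faces where the co-orientation points out, and $\partial_-X_\alpha$ the union of those where it points in. If $S$ is the oriented sum of the surfaces, then $Z|S$ is obtained from the regions by inserting an $I$-bundle along the double curves. Writing $S^\pm$ for the two sides of $S$, we get, with any coefficients,
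\begin{equation}\label{sum}
H_*(Z|S,S^\pm)=\bigoplus_\alpha H_*(X_\alpha,\partial_\pm X_\alpha).
\end{equation}

Make the surfaces subcomplexes, and assign each cell lying in them to the region on its positive side. Signed crossing numbers give each region of the universal cover an integer {\it height}. The cellular differential splits as $\partial=\partial_0+\partial'$, where $\partial_0$ is the differential of the pairs $(X_\alpha,\partial_+X_\alpha)$ and $\partial'$ raises height. Suppose $h$ is a height-preserving contraction of $\partial_0$ over some ring. Then
\begin{equation}\label{perturb}
\partial h+h\partial=1+y,\qquad y=\partial'h+h\partial',
\end{equation}
and $y$ raises height. If $\sum(-y)^i$ makes sense in the ring, the whole complex is acyclic.

Now let $Z$ be orientable and irreducible, with nonempty incompressible toral boundary, and let $\pi=\pi_1Z$. We use two theorems.

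\begin{itemize}
\item (Herrmann [He, Theorems 1.1 and 1.2]) A taut sutured manifold with incompressible sutures and infinite fundamental group is $\ell^2$-acyclic relative to $R_+$, and relative to $R_-$. In particular, if $S\subset Z$ is incompressible and norm-minimizing, without spheres or disks, then both pairs $(Z|S,S^\pm)$ are acyclic over $\cD(\pi)$.
\item (Friedl--L\"uck [FL]) For $w\in H^1(\pi;\BR)$, the lowest $w$-degree extends from $\BQ\pi$ to a valuation $v_w$ on $\cD(\pi)$. For fixed $\xi\neq0$, the function $w\mapsto v_w(\xi)$ is continuous and piecewise linear. The torsion $\tau(Z)$ over $\cD(\pi)$, normalized like the Alexander polynomial, satisfies $x(w)=-v_w\tau(Z)-v_{-w}\tau(Z)$.
\end{itemize}

The following is a form of the leading coefficient formula; compare [BFH, Du].

\begin{lem}\label{leading}
Let $S$ be dual to $\sigma\neq0$, and suppose both pairs $(Z|S,S^\pm)$ are acyclic over $\cD(\pi)$. Then $x(\sigma)=-\chi(S)$. Moreover there is a linear function $\lambda$ such that, for every $w$ and all large $K$,
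\[
x(K\sigma+w)=Kx(\sigma)+\lambda(w)-v_w\tau(Z|S,S^+)-v_{-w}\tau(Z|S,S^-).
\]
\end{lem}

\begin{proof}
By the splitting of $\partial$, the part of $\tau(Z)$ of lowest $\sigma$-degree is the torsion of $\partial_0$. This equals $\tau(Z|S,S^+)$ up to a signed group element, and its degree is the alternating sum of the heights of the chosen lifts of the cells. The part of highest degree is found in the same way, by assigning the cells of $S$ to the negative side. This lowers their heights by one, so the two degrees differ by $-\chi(S)$. For large $K$, the valuations $v_{\pm(K\sigma+w)}$ see only these two parts.
\end{proof}

\subsection{Flows:}\label{flows}
We also use the following results.

\begin{itemize}
\item ([CL2]) On a closed hyperbolic 3-manifold there is a canonical bijection between the components of the space of uniform quasimorphisms and the pseudo-Anosov flows without perfect fits, taken up to orbit equivalence homotopic to the identity.
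\item (Agol--Gu\'eritaud; see [LMT]) The orbit space of such a flow, with its two foliations, canonically determines a veering triangulation of the complement of the singular orbits. The meridian of a $q$-pronged orbit has intersection number $q$ with the ladderpole curves.
\item (Schleimer--Segerman; see [AT]) Fill a veering triangulation along slopes which each have intersection number at least $3$ with the ladderpole curves. Then the resulting manifold has a pseudo-Anosov flow without perfect fits.
\end{itemize}

\section{Ordering the Handlebody Groups}

Let $c=c_1\cup\dots\cup c_k$ cut $\Sigma$ into two connected surfaces $F_1,F_2$ of genus $\lfloor g/2\rfloor\geq2$. Each has free fundamental group of rank $g$. Choose disjoint curves $b_1,\dots,b_k$ such that:
\begin{itemize}
\item $b_j$ meets $c$ in exactly two points, both on $c_j$;
\item the arc $b_j\cap F_1$ cuts a one-holed torus off $F_1$;
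\item the arc $b_j\cap F_2$ does not separate $F_2$.
\end{itemize}
Let $\delta_j\subset F_2$ be the boundary component of a neighborhood of $b_j\cup c_j$ on the side of this one-holed torus. It is homologous to $b_j$, and does not separate $F_2$.

Write $D_b$ for the Dehn twist about $b$. For $m\in\BZ^k$, let $c^m$, $c_j^m$ and $F_i^m$ be the images of $c$, $c_j$ and $F_i$ under $\prod D_{b_j}^{m_j}$, and put
\[
f_{m,n}=\prod_jD_{c_j^m}^{\,n_j}.
\]
Since $[b_j]=[\delta_j]$, the classes $[c^m_j]$ and the subspaces $H_1(F_i^m;\BR)\subset H_1(\Sigma;\BR)$ do not depend on $m$. All the curves $b_j$ and $c_j^m$ are disjoint from $\delta_1$.

Call a handlebody {\it distant} if its meridians have distance at least $d_0$ from $\delta_1$.

\begin{lem}\label{distant}
If $d_0=d_0(g)$ is large, a distant handlebody $V$ has the following properties.
\begin{enumerate}
\item Let $e$ be a curve within distance $2$ of $\delta_1$. Then $\Sigma-e$ is incompressible, and every incompressible annulus with boundary in $\Sigma-e$ is boundary parallel.
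\item Suppose a sutured structure on $V$ has essential sutures within distance $2$ of $\delta_1$, and $\chi(R_+)=\chi(R_-)$. Then it is taut.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q\subset V$ be connected, incompressible and not boundary parallel, with $\chi(Q)\geq-2g$. Boundedly many boundary compressions turn $Q$ into a meridian disk, and each moves the boundary a bounded distance. So $\partial Q$ is far from $\delta_1$. This gives (1).

For (2), it shows that a norm-minimizing surface homologous to $R_+$ is a union of boundary parallel pieces. Pushed into $\partial V$, these pieces form a chain $R_++i[\partial V]$ for some integer $i$. So they cover all of $R_+$ or all of $R_-$.
\end{proof}

By the annulus theorem, (1) implies that loops in $\Sigma-e$ which are homotopic in $V$ are homotopic in $\Sigma$.

For distant $V,W$, let $E^m$ be the exterior of $c^m$ in $V\cup_\Sigma W$. It is the union of $V$ and $W$ along $F_1^m\cup F_2^m$. By (1) it is irreducible, atoroidal and not Seifert fibered, so it is hyperbolic. The groups $G_V=\pi_1V$ and $G_W=\pi_1W$ inject in $\pi_1E^m$.

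The next lemma uses an idea of Perron and Rolfsen [PR].

\begin{lem}\label{order}
There are nonempty open sets $U_1,U_2$ of Lagrangians, all complementary to both $H_1(F_i;\BR)$, with the following property. Let $V,W$ have Lagrangians in $U_1,U_2$. Then there are classes $u_V\in H^1(V;\BR)$ and $u_W\in H^1(W;\BR)$, zero on each $c_j$ and nonzero on each $b_j$, such that for every $m$ there is a homomorphism from $\pi_1E^m$ to a bi-ordered group which is injective on $G_V$ and $G_W$ and induces orders led by $u_V$ and $u_W$.
\end{lem}

\begin{proof}
When the Lagrangians are complementary to the $H_1(F_i)$, the isomorphisms of real homology
\[
H_1(F_2)\to H_1(V)\leftarrow H_1(F_1)\to H_1(W)\leftarrow H_1(F_2)
\]
compose to an automorphism $\Psi$. It fixes the classes $[c_j]$ and is the same for all $m$.

For the two handlebodies of an open book with page $F_2$, the map $\Psi$ is the homological monodromy. Choose the monodromy so that, modulo the $[c_j]$, its eigenvalues are simple, positive and different from $1$, and some eigencovector $u$ is nonzero on each $\delta_j$. These conditions are open, which defines $U_1$ and $U_2$. Let $u_V,u_W$ be the extensions of $u$.

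Each inclusion of $\pi_1F_i^m$ in $G_V$ or $G_W$ is a map of free groups which is an isomorphism on real homology. So it is an isomorphism on real Malcev completions. Identify all the completions with that of $\pi_1F_2^m$, say $\hat G$. We obtain a homomorphism $\pi_1E^m\to\hat G\rtimes\BZ$, injective on $G_V$ and $G_W$, where the generator of $\BZ$ acts by $\Psi$ on the abelianization.

On each quotient of the lower central series of $\hat G$, this generator has positive eigenvalues. So it preserves a lexicographic order there. On the first quotient we take $u$ as the first coordinate. Call an element of $\hat G$ positive if its first nonzero term is positive. This is a bi-order invariant under $\BZ$, and it extends lexicographically to $\hat G\rtimes\BZ$.
\end{proof}

\section{Bounding the Winding}

Let $V$ be distant, with Lagrangian complementary to both $H_1(F_i;\BR)$, and let $G=\pi_1V$. The pair $(V,F_i^m)$ is chain equivalent to a two-term complex whose differential is a $g\times g$ Fox matrix $J_i$ over $\BZ G$. The augmentation of $J_i$ is invertible, so $J_i$ is invertible over $\cD(G)$.

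\begin{defn}
A subset of $G$ has {\it bounded winding} about a curve $e$ if, as $\gamma$ ranges over the subset, the segments $[1,\gamma]$ in the Cayley tree have uniformly bounded overlap with the axes of the conjugates of $e$. A matrix of series has bounded winding if the supports of its entries do.
\end{defn}

\begin{thm}\label{winding}
Let $u\in H^1(V;\BR)$ be zero on each component of $c$ and nonzero on $b_j$. Fix $m_i$ for $i\neq j$. Then the following holds for every $m_j\in\BZ$, with at most one exception. For every bi-order led by $u$, the ascending expansion of $J_1^{-1}$ and the descending expansion of $J_2^{-1}$ have bounded winding about $c_j^m$.
\end{thm}

\begin{proof}
We absorb the other twist into $c$, and write $b,\delta,m$ for $b_j,\delta_j,m_j$.

Push $b$ slightly into $V$ and drill it out. Call the result $Y$ and the new boundary torus $T$. Let $A\subset Y$ be the vertical annulus from $\Sigma$ to $T$. Then $Y|A$ is a copy of $V$, and
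\[
\pi_1Y=\langle G,t\mid tb=bt\rangle .
\]
Filling $T$ along $tb^{-m}$ gives back $V$, with $F_i$ in the position $F_i^m$. For $r\in\BR$, let $u_r\in H^1(Y;\BR)$ be the extension of $u$ with $u_r(t)=r$. We proceed in six steps.

\medskip

(1) {\it The exceptional exponent.}

Give $Y$ the sutured structure $R_+=F_1$, $R_-=F_2$, and decompose it along $A$ with either co-orientation. The result is $V$, where the suture $c_j$ has been replaced by $b$ and two boundary curves of a neighborhood of $b\cup c_j$. This is taut by Lemma \ref{distant}. Hence $Y$ is taut [Ga], and the torsions $\tau(Y,F_i)$ are defined.

The arc $b\cap F_2$ is nonseparating. So $\pi_1F_2$ has a basis which maps to $z_1,\dots,z_{g-1},z_gt$, with $z_i\in G$. Write $d$ for the Fox differential. The relation $tb=bt$ gives $dt=(1-t)(1-b)^{-1}db$. After eliminating $dt$, the Fox matrix of $(Y,F_2)$ has rows
\[
dz_1,\ \dots,\ dz_{g-1},\quad dz_g+z_g(1-t)(1-b)^{-1}db .
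\]
The first $g-1$ rows are rows of $J_2$, so they are independent. Column operations over $\cD(G)$ now give
\[
\tau(Y,F_2)=\xi_0\,(\xi_1-z_gt\,\xi_2),\qquad \xi_0,\xi_1,\xi_2\in\cD(G).
\]
Therefore $r\mapsto v_{-u_r}\tau(Y,F_2)$ is affine on each side of the single point
\[
r_0(u)=v_{-u}(z_g\xi_2)-v_{-u}(\xi_1).
\]
(If $\xi_1$ or $\xi_2$ is zero, put $r_0=0$.) By Poincar\'e duality, $\tau(Y,F_1)$ is the image of $\tau(Y,F_2)$ under the standard involution, up to a signed group element. So the same holds for $r\mapsto v_{u_r}\tau(Y,F_1)$.

We prove the conclusion whenever $mu(b)\neq r_0(u)$.

We may assume that $u$ is rational. Indeed, take a finite positive set $\cA$ such that $\cA$ serves for $J_1^{-1}$ and $\cA^{-1}$ serves for $J_2^{-1}$ in Lemma \ref{alphabet}. Take a rational $u'$ close to $u$ which vanishes on $\ker u\subset G$. Order $G$ first by $u'$, and then by the old order. The set $\cA$ remains positive, so the two expansions do not change. Since $r_0$ is continuous, $mu'(b)\neq r_0(u')$.

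Put $r=mu(b)$. We treat the case $r>r_0$. The other case is the same, with the co-orientation of $A$ reversed.

\medskip

(2) {\it A class with a summand containing $A$.}

Let $Z$ be obtained by gluing $Y$ to its mirror image $\bar Y$, by the identity on $F_1$ and by $D_\delta^L$ on $F_2$. The integer $L$ is chosen below. The manifold $Z$ is irreducible, with incompressible toral boundary. It is also atoroidal. To see this, note that by Lemma \ref{distant} the curve $b$ is neither a proper power in $G$ nor homotopic in $V$ into an $F_i$. So $Y$ is atoroidal, and every incompressible annulus in $Y$ with boundary in $F_1\cup F_2$ is boundary parallel.

Let $R=F_1\cup F_2$, co-oriented out of $Y$ along $F_1$ and into $Y$ along $F_2$, and let $\rho$ be its dual class. The annuli $A$ and $\bar A$ join along two arcs to form a four-holed sphere $P$. Its boundary consists of $b$, $\bar b$, and two oppositely oriented meridians of $c_j$. Let $a$ be its dual class. On $Y$ we have $a|_G=0$ and $a(t)=1$.

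The two regions cut out by $P\cup R$ are taut by Step (1). So \eqref{sum} and Lemma \ref{leading} give $x(K\rho+a)=Kx(\rho)+2$ for $K\geq1$.

The restriction of $u_s$ to $F_1$ is independent of $s$. On $F_2$, the twist $D_\delta^L$ shifts the parameter $s$ by $\pm Lu(b)$. So there is a line of classes $w_s=w_0+sa$ on $Z$, with $w_0$ rational, restricting to $u_s$ on $Y$ and to the mirror of $u_{s\pm Lu(b)}$ on $\bar Y$. Set
\[
\Phi(w)=x(K\rho+w)-Kx(\rho),\qquad K\text{ large}.
\]
By Lemma \ref{leading}, $\Phi(w_s)$ is the sum of an affine function, a term from $Y$, and a term from $\bar Y$. The term from $Y$ is affine for $s\geq r_0$. As $u(b)\neq0$, we can choose $L$ so that the term from $\bar Y$ is also affine for $s\geq r_0$. The slope of $\Phi(w_s)$ on this ray is
\[
\lim_{s\to\infty}\Phi(w_s)/s=\Phi(a)=2 .
\]
Since $r$ is interior to the ray, an integral class $w=\ell(K\rho+w_r)$ with $K$ and $\ell$ large satisfies
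\begin{equation}\label{add}
x(w)=x(w-a-\rho)-\chi(P)-\chi(R).
\end{equation}

\medskip

(3) {\it A norm-minimizing surface with $P$ and $R$ as summands.}

Let $S'$ be an incompressible norm-minimizing surface dual to $w-a-\rho$, without spheres or tori. We take its boundary straight and coherently oriented on each torus. On the tori around $c$ this boundary is parallel to $\partial R$, with the same orientation. Let $S_1$ be the oriented sum of $P$ and $R$. It is norm-minimizing by Step (2), and incompressible. Choose $S'$ to minimize first the number of points of $S'\cap P\cap R$, and then the number of curves of $S'\cap S_1$.

Let $S$ be the oriented sum of $S'$, $P$ and $R$. Its boundary curves are essential, and coherently oriented on each torus. They have slope $c_j$ on the torus around $c_j$, and slope $tb^{-m}$ on $T$. In particular $S$ has no disk components.

No circle of $S'\cap S_1$ is inessential. Otherwise take an innermost disk in $S_1$, and use it to replace the disk in $S'$ with the same boundary. Push the new disk off $S_1$, and across any segment of $P\cap R$ along which it runs. This lowers the complexity of $S'$. It follows that $S$ has no spheres, so it is norm-minimizing by \eqref{add}.

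Nor does $S$ have tori. A torus of $S$ cannot be boundary parallel, because $w$ is nonzero on every boundary torus. So it is compressible, and an innermost one bounds a component of $Z|S$ disjoint from $\partial Z$. This component meets only one side of $S$, so it is a single region. Its boundary consists of annuli in $S'$ and annuli in $S_1$. Exchanging the former for the latter again lowers the complexity of $S'$.

Hence $S$ is incompressible. Let $X_\alpha$ be the regions cut out by $S'\cup P\cup R$, and let $H_\alpha$ be the image of $\pi_1X_\alpha$ in $\pi_1Z$. Each $H_\alpha$ is conjugate into $G$ or its mirror, since $X_\alpha$ misses $P\cup R$. By Herrmann's theorem and \eqref{sum},
\begin{equation}\label{acyclic}
\text{both pairs }(X_\alpha,\partial_\pm X_\alpha)\text{ are acyclic over }\cD(H_\alpha).
\end{equation}

\medskip

(4) {\it The surface stays incompressible when $T$ is filled.}

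Fill $T$ along $tb^{-m}$ to get $\hat Z=V\cup\bar Y$, and cap off $S$ by meridian disks to get $\hat S$. The surfaces $F_i^m$ are incompressible in $V$. So $\hat Z$ is irreducible with incompressible boundary, and every $H_\alpha$ injects in $\pi_1\hat Z$. Also $\hat Z|\hat S$ is obtained from $Z|S$ by attaching products $D^2\times I$. So \eqref{acyclic} and Lemma \ref{leading} give $x([\hat S])=-\chi(\hat S)$.

The class $a$ takes the same value $\pm1$ on all the boundary curves of $S$ in $T$. This implies:

\begin{quote}
$(*)$ If the boundary curves of a subsurface of $\hat S$ lie in $S$, and $a$ vanishes on them, then the subsurface contains no capping disk.
\end{quote}

In particular no new closed components appear. So $\hat S$ has no spheres, disks or tori, and it is norm-minimizing. Hence it is incompressible.

\medskip

(5) {\it No nontrivial power of $c_j$ is homotopic in $\hat Z$ into a region $X_\alpha$.}

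Shrink the regions slightly. Then $\hat Z|\hat S$ is the union of the regions and a product $\Pi\times I$, which contains the $I$-bundle along the double curves, collars of the annuli in $\partial\hat Z$, and the new products $D^2\times I$. Call a boundary curve of $\Pi$ {\it inner} if it is not on $\partial\hat Z$. Inner curves lie on regions, so they miss $P$.

Let $\Pi_0$ be a component of $\Pi$ with a boundary curve on the torus around $c_j$. An inner curve of $\Pi_0$ which is null-homotopic in $\hat Z$ bounds disks in $\hat S$ at the top and at the bottom. These cut off a ball $D^2\times I$. Add all such balls to $\Pi_0\times I$, and call the result $\Pi_1\times I$. Its frontier consists of incompressible annuli.

We claim that no nontrivial power of $c_j$ is homotopic in $\Pi_1$ to a power of an inner curve. Otherwise $\Pi_1$ is an annulus between $c_j$ and an inner curve. By $(*)$ this annulus lies in $Z$, so $c_j$ can be homotoped off $P$ in $Z$. But $P$ is incompressible and boundary incompressible, and $c_j$ crosses two of its boundary curves essentially. This is a contradiction.

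Now suppose there is a homotopy from a power of $c_j$ to a loop in a region. Choose one meeting $\hat S$ in as few circles as possible. They are all essential. If there are none, the homotopy crosses the frontier of some $\Pi_1\times I$ in an essential circle, contrary to the claim.

Otherwise let $e\subset\hat S$ be the first circle, and consider the part of the homotopy from the power of $c_j$ to $e$. By the claim it meets the frontier of $\Pi_1\times I$ in no essential circle. Inessential circles can be removed. Each remaining arc has both ends on $e$. Since $\hat S$ is $\pi_1$-injective, outermost arcs can be removed by a homotopy of $e$ in $\hat S$. Thus $e$ is homotopic in $\hat S$ to a power of a boundary curve $c_j$. We can restart the homotopy on the other side of this boundary curve, with one circle fewer. This contradiction proves (5).

\medskip

(6) {\it Conclusion.}

Let $\cR\subset\BQ((G))$ be the subring of series with bounded winding about $c_j^m$. The filling gives a map $\pi_1Y\to G$, and we use it to take coefficients in $\cR$. Apply Section \ref{cutting} to the pair $(Y,F_1)$, cut by $S'\cap Y$ and $A$. The dual class of these surfaces is $\ell u_r$, which is the pullback of $\ell u$. So heights are defined in the $G$-cover.

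By \eqref{acyclic}, $\partial_0$ has a contraction $h$ whose entries are series supported in the groups $H_\alpha\leq G$. These groups are finitely generated and lie in $\ker u$. By Step (5), they contain no conjugate of a nontrivial power of $c_j^m$. So a long power of $c_j^m$ cannot be read in their finite core graphs, and they have bounded winding.

Let $y$ be as in \eqref{perturb}. The sum $\sum(-y)^i$ converges in $\BQ((G))$, because the order is led by $u$. Each element of its support is a product $\gamma_1\cdots\gamma_n$, where the factors lie in a fixed finite union of sets $\beta H_\alpha\beta'$, and
\[
\ell u(\gamma_{i+1}\cdots\gamma_{i'})\geq i'-i-C\qquad(i<i').
\]
The segment $[1,\gamma_1\cdots\gamma_n]$ is covered by the consecutive translates of the segments $[1,\gamma_i]$. The variation of $u$ is uniformly bounded on each of these. It is also uniformly bounded on the axis of any conjugate of $c_j^m$, since $u(c_j^m)=0$. By the inequality above, only boundedly many of the segments meet a given axis, and each has bounded overlap with it. Hence $\sum(-y)^i$ has entries in $\cR$, and $(Y,F_1)$ is acyclic over $\cR$.

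The pair $(V,Y)$ is acyclic over $\cR$ as well, since $1-b$ is invertible in $\cR$. Therefore $J_1$ is invertible over $\cR$. The same argument, with the reversed order and the pairs $(X_\alpha,\partial_-X_\alpha)$, applies to $J_2$.
\end{proof}

\section{Uniform Quasimorphisms}

Let $V,W$ be as in Theorem B, with the orders of Lemma \ref{order}. Consider the following four expansions:
\begin{itemize}
\item the ascending inverses of the Fox matrices of $(V,F_1^m)$ and $(W,F_2^m)$;
\item the descending inverses of the Fox matrices of $(V,F_2^m)$ and $(W,F_1^m)$.
\end{itemize}
Call $m$ {\it good} if all four have bounded winding about every $c_j^m$. Apply Theorem \ref{winding} to $(V,u_V)$, and to $(W,-u_W)$ with the reversed order. The classes $u_V,u_W$ do not depend on $m$. So all but a fraction at most $2k/K$ of the points of $\{1,\dots,K\}^k$ are good.

Fix a good $m$ and drop it from the notation. Let $O_p$ be the orbifold obtained by filling $E$ along the slopes $c_j$, with cone angle $2\pi/p$. It is hyperbolic for large $p$. Put $\Gamma=\pi_1O_p$.

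\begin{thm}\label{orbifold}
For large $p$, the group $\Gamma$ has a uniform quasimorphism.
\end{thm}

\begin{proof}
Let $\cE\subset G_V\cup G_W$ consist of the supports of the two ascending expansions, together with the inverses of the elements in the supports of the two descending ones. By Lemma \ref{alphabet}, up to multiplication on each side by elements of a finite set, every element of $\cE$ is a word in a fixed finite positive subset of $G_V$ or of $G_W$. Fix a point $o\in\hyp^3=\tilde E$.

\medskip

(1) {\it These words trace uniform quasigeodesics in $\hyp^3$.}

The group $G_V$ is not a virtual fiber, since $V$ is not an $I$-bundle with horizontal boundary $F_1\cup F_2$. So it is geometrically finite, by tameness and the covering theorem [Can]. By Lemma \ref{distant}, its maximal parabolic subgroups are the conjugates of the groups $\langle c_j\rangle$. Geodesics in its Cayley tree with bounded overlap with the corresponding axes therefore map to uniform quasigeodesics in $\hyp^3$; see [Fa]. Our words follow such geodesics by Lemma \ref{alphabet}, since $m$ is good. The same holds for $G_W$.

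In particular, the segments $[o,\gamma o]$ with $\gamma\in\cE$ project into a compact part of $E$. Let $\Lambda\subset T^1E$ be the set of limits of their forward tangent vectors, taken at points whose distance from both ends tends to infinity. This set is compact.

\medskip

(2) {\it $\Lambda$ is disjoint from $-\Lambda$.}

Otherwise translates of two of the segments run close together, in opposite directions, for an arbitrarily long time. Let $\alpha_i$ and $\beta_j$ be the vertices of the corresponding prefix paths in $\pi_1E$. Along the overlap, each $\alpha_io$ is boundedly close to some $\beta_{j(i)}o$. So $\alpha_i^{-1}\beta_{j(i)}$ lies in a fixed finite set. It takes the same value $\kappa$ at two indices $i<i'$ which are far apart, and then $j(i')<j(i)$. We get
\[
\alpha_i^{-1}\alpha_{i'}=\kappa\,\bigl(\beta_{j(i')}^{-1}\beta_{j(i)}\bigr)^{-1}\kappa^{-1}.
\]
In the bi-ordered group of Lemma \ref{order}, the left side is positive and the right side is negative. This is impossible.

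\medskip

(3) {\it Construction of the quasimorphism.}

By (2), there is a smooth, compactly supported function $f$ on $T^1E$ with $f(-v)=-f(v)$ and $f=1$ near $\Lambda$. For large $p$, the Gromov--Thurston construction [BH] gives $O_p$ a negatively curved metric which agrees with that of $E$ on a compact set containing all our segments and the projection of the support of $f$. Using geodesics of this metric, define
\[
\phi_0(\gamma)=\int_{[o,\gamma o]}f,\qquad\gamma\in\Gamma .
\]
The sides of a geodesic triangle approach each other exponentially, and $f$ is odd and Lipschitz. So $\phi_0$ is a quasimorphism, as in [BG]. It satisfies $\phi_0(\gamma^{-1})=-\phi_0(\gamma)$. Pull it back to $\pi_1E$. By the definition of $\Lambda$, we have $\phi_0(\gamma)\geq d(o,\gamma o)-C$ for $\gamma\in\cE$. So the two ascending inverses have entries in $\Nov(\phi_0)$, and the two descending ones have entries in $\Nov(-\phi_0)$.

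Co-orient $F_1\cup F_2\subset E$ out of $V$ along $F_1$ and into $V$ along $F_2$. Its dual class $\rho$ vanishes on $G_V$ and $G_W$, and descends to $\Gamma$. Put $\phi=\phi_0+s\rho$ with $s$ large.

Cut $E$ along $F_1\cup F_2$ as in Section \ref{cutting}. The complex $\partial_0$ is that of $(V,F_1)\sqcup(W,F_2)$. It has a contraction $h$ over $\Nov(\phi)$ which does not depend on $s$. On the support of $y^i$ in \eqref{perturb}, we have $\phi_0\geq-Ci$ and $\rho\geq i-C$. So $\sum(-y)^i$ converges in $\Nov(\phi)$ once $s>C$, and $H_*(E;\Nov(\phi))=0$. The descending inverses give $H_*(E;\Nov(-\phi))=0$ in the same way.

By Lemma \ref{sikorav}, $\phi$ is uniform on $\pi_1E$. Its coarse level sets map onto those in $\Gamma$, so it is uniform on $\Gamma$.
\end{proof}

\section{Pseudo-Anosov Flows}

\begin{thm}\label{filling}
Let $m$ be good. Then there are sets $I_j\subset\BZ$, each with at most five elements, such that $V\cup_\Sigma f_{m,n}W$ has a pseudo-Anosov flow without perfect fits whenever $n_j\notin I_j$ for all $j$.
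\end{thm}

\begin{proof}
Take a large prime $p\geq5$ in Theorem \ref{orbifold}, and take $\phi$ homogeneous. Let $\Gamma'\leq\Gamma$ be a torsion-free normal subgroup of finite index, and put $M'=\hyp^3/\Gamma'$ and $\Delta=\Gamma/\Gamma'$. The restriction of $\phi$ to $\Gamma'$ is uniform. By Section \ref{flows}, it determines a pseudo-Anosov flow without perfect fits on $M'$.

This restriction is invariant under conjugation by $\Gamma$. Since the correspondence is canonical, each such conjugation is realized by an automorphism of the orbit space preserving the two foliations. The automorphism is unique, because periodic points are dense and are determined by their stabilizers. So the action of $\Gamma'$ on the orbit space extends to $\Gamma$.

It follows that $\Delta$ acts on the veering triangulation of the complement of the singular orbits, preserving the meridians. Extend this action in the standard way over the solid tori. We get an action on $M'$ which induces the same outer automorphisms as the deck action. It is conjugate to an isometric action by [DL], and so to the deck action by Mostow rigidity. Thus its quotient is $O_p$.

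An automorphism of order $p$ of a veering triangulation has no fixed point. Indeed, it would fix a cell pointwise. If the cell is an edge, it would preserve the two dihedral angles $\pi$ at that edge. In every case it would fix a tetrahedron pointwise, and be the identity.

So the cone locus of $O_p$ consists of images of singular orbits, and the veering triangulation descends to the complement of a link in $E$. The meridian of each component of this link lifts homeomorphically to the meridian of a singular orbit. Hence it has intersection number at least $3$ with the ladderpole curves.

Let $l_j$ be the ladderpole curves on the $j$th cusp of $E$. The $p$-fold cover of the slope $c_j$ is the meridian of a singular orbit, so $\langle c_j,l_j\rangle\neq0$. The manifold $V\cup_\Sigma f_{m,n}W$ is the filling of $E$ along the slopes $\mu_j+n_jc_j$, where $\mu_j$ is a suitably oriented meridian. The inequality $|\langle\mu_j+n_jc_j,l_j\rangle|\geq3$ fails for at most five integers $n_j$. The last result quoted in Section \ref{flows} now gives the flow.
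\end{proof}

The excluded pairs $(m,n)$ form a fraction at most $2k/K+5k/K\leq14/K$ of $\{1,\dots,K\}^{2k}$. This proves Theorem B.

\section{Random 3-Manifolds}

\begin{lem}\label{lagrangian}
For every nonempty open set $U$ of Lagrangians there are $\theta\in\Mod(\Sigma)$ and $C$ such that, for every Lagrangian $\mathcal L$, we have $\theta^i\mathcal L\in U$ for all but at most $C$ integers $i$.
\end{lem}

\begin{proof}
Choose $g$ disjoint curves whose classes span a Lagrangian in $U$, and let $\theta$ be the product of the twists about them. In symplectic coordinates $\theta(\xi,\eta)=(\xi+\eta,\eta)$, and $\{\eta=0\}\in U$. After a simultaneous orthogonal change of $\xi$ and $\eta$, any $\mathcal L$ is a sum of $g$ lines, one in each coordinate plane. All but boundedly many powers of a shear take a given line close to the axis of the shear.
\end{proof}

\begin{proof}[Proof of Theorem A]
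Fix $\epsilon>0$. Let $\theta_1,\theta_2$ and $C$ be given by Lemma \ref{lagrangian} for $U_1,U_2$, and choose $K$ with $(2C+14)/K<\epsilon$. Let $\nu$ be the law of
\[
\sigma=\theta_1^{-i}\,f_{m,n}\,\theta_2^{\,i'},
\]
where $i$, $i'$ and all coordinates of $m,n$ are independent and uniform in $\{1,\dots,K\}$.

The group $\Mod(\Sigma)$ is perfect, so the random walk is aperiodic. Hence the support of some convolution power $\mu^{*q}$ contains that of $\nu$. Write $\mu^{*q}=\kappa\nu+(1-\kappa)\nu'$, with $\kappa>0$ and $\nu'$ a probability measure. We can sample a block of $q$ steps by first {\it marking} it with probability $\kappa$, and then using $\nu$ if it is marked and $\nu'$ if it is not.

Choose $B$ with $(1-\kappa)^B<\epsilon$, and sample $B$ consecutive blocks in the middle of the walk in this way. If some block is marked, write $\omega_N=\omega'\sigma\omega''$, where $\sigma$ is the first marked block. Then
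\[
M_N\cong V\cup_\Sigma f_{m,n}W,\qquad V=\theta_1^{\,i}\,\omega'^{-1}V_0,\qquad W=\theta_2^{\,i'}\omega''V_0 .
\]

By Maher's theorem [Ma], the Hempel distance of a random Heegaard splitting tends to infinity in probability. Apply this to the parts of the walk before and after the $B$ blocks. The blocks themselves, and the elements $\theta_1^{\,i}$ and $\theta_2^{\,i'}$, range over a finite set independent of $N$. So the probability that $V$ or $W$ is not distant tends to zero.

Now condition on the position of the first marked block and on $\omega',\omega''$. The parameters $i,i',m,n$ are still independent and uniform. By Lemma \ref{lagrangian}, the Lagrangians of $V,W$ lie in $U_1,U_2$ except with probability at most $2C/K$. When they do, and $V,W$ are distant, Theorem B gives a flow except with probability at most $14/K$.

So the probability that $M_N$ has no pseudo-Anosov flow without perfect fits is at most $2\epsilon+o(1)$, and $\epsilon$ was arbitrary. Finally, $M_N$ is hyperbolic with probability tending to $1$ [Ma]. The flow then gives a uniform quasimorphism by [CL2], and its homogenization is a uniform 1-cochain by [HT].
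\end{proof}

\section{Concluding Remarks}

Our proof does not cover genus $2$ and $3$. In those cases $F_1$ has no room for the separating arcs $b_j\cap F_1$. With other arcs, the eigencovector in Lemma \ref{order} depends on $m$, and Theorem \ref{winding} no longer bounds the number of bad exponents. We expect Theorem A to hold for every $g\geq2$.

The argument gives no rate of convergence. It also does not produce a slithering, so it is natural to ask whether a random 3-manifold slithers around the circle.

\end{document}
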